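\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{co}[thry]{Corollary}
\newtheorem{lm}[thry]{Lemma}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\LL{\mathcal L}\def\HH{\mathcal H}\def\OO{\mathcal O}
\def\dbar{\bar\partial}\def\tY{\tilde Y}
\def\pf{\noindent{\bf Proof: }}
\def\qed{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Rational curves on locally conformally K\"ahler manifolds with $b_1=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We extend the existence theorem for curves on class $VII$ surfaces to arbitrary dimension. Let $X$ be a compact locally conformally K\"ahler manifold with $b_1=1$, whose Lee class avoids a finite set determined by the homotopy type of $X$. We prove that $X$ contains a curve, and that the rational curves in its infinite cyclic cover generate a submodule of full rank in the second homology. In particular:

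{\it Every locally conformally K\"ahler manifold homeomorphic to $(S^1\times S^{2n-1})\,\#\,b\,\overline{\C\P}{}^n$ contains $b$ rational curves with homologically independent lifts.}

The proof fills in the small end of the cover. The deck transformation becomes a bimeromorphic contraction, and the rational curves come from the resolution of its iterates.
\end{abstract}

\section{Introduction}

\subsection{The main result}

Class $VII$ consists of the compact complex surfaces with $b_1=1$ and Kodaira dimension $-\infty$. For $b_2>0$ their classification is a question about the existence of curves. Teleman \cite{Te1} proved that such a surface has a curve when $b_2=1$, and obtained a cycle of curves on the minimal ones with $b_2=2$ \cite{Te2}. The general case was settled this year in \cite{OAI}; see \cite{Li} for a detailed account.

\begin{thry}\label{known}
A minimal class $VII$ surface with $b_2>0$ contains $b_2$ rational curves.
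\end{thry}

By \cite{DOT} this statement is equivalent to the Global Spherical Shell conjecture. The proofs rely on instantons or on the index formula for surfaces, so they are confined to dimension two. Our purpose is to remove the restriction on the dimension.

The numerical conditions alone no longer suffice. The product of an Inoue--Bombieri surface and a K3 surface without curves has $b_1=1$, $b_2>0$, Kodaira dimension $-\infty$, and no curve. However, by a theorem of Brunella \cite{Bru}, all the surfaces of Theorem \ref{known} are locally conformally K\"ahler (LCK). This is the property we retain.

Let $X$ be a compact connected complex manifold of dimension $n\geq2$. By an {\it LCK form} we mean a K\"ahler form $\omega$ on a connected infinite cyclic cover $Y\to X$ such that
$$\gamma^*\omega=c\,\omega\ ,\qquad c>1\ ,$$
for a generator $\gamma$ of the deck group. If $b_1(X)=1$, every LCK metric on $X$ comes from such a form. For a form $w$ on $Y$ put $w_k:=(\gamma^{-k})^*w$. We call $\omega$ {\it regular} if
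\begin{equation}\label{reg}
\omega=\sum_{k\in\Z}c^kw_k
\end{equation}
for a closed real 2-form $w$ with compact support. This holds whenever $c$ is not an eigenvalue of $\gamma_*$ on $H_2(Y,\R)$ (Lemma \ref{crit}). Thus it can fail only for finitely many algebraic numbers $c$, determined by the topology.

The space $H_2(Y,\R)$ is a finitely generated module over $\Lambda:=\R[T,T^{-1}]$, with $T=\gamma_*$. Its rank $\beta_2$ is the second Novikov Betti number. We prove:

\begin{thry}\label{main}
Let $X$ be a compact complex manifold of dimension $n\geq 2$ with a regular LCK form. Then $X$ contains a compact curve. More precisely:
\begin{enumerate}
\item $X$ contains $\beta_2$ rational curves whose lifts are $\Lambda$-linearly independent in $H_2(Y,\R)$.
\item If $\beta_2=0$, then $X$ is a submanifold of a linear Hopf manifold, it contains a non-separating strongly pseudoconvex hypersurface, and its Euler characteristic vanishes.
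\end{enumerate}
In particular, if the Euler characteristic of $X$ is not zero, $X$ contains a rational curve.
\end{thry}

The number of independent classes in 1.\ is the largest possible. For the topological types which generalize those of Theorem \ref{known}, the module $H_2(Y,\R)$ is free of rank $b_2(X)$, and no condition on the metric remains:

\begin{co}\label{cor}
Let $X$ be a compact LCK manifold homotopy equivalent to $(S^1\times S^{2n-1})\,\#\,N$, where $N$ is a closed oriented manifold with $b_1(N)=0$. Then $X$ contains a curve, and it contains $b_2(X)$ rational curves with $\Lambda$-independent lifts.
\end{co}

The case $N=\overline{\C\P}{}^n$ is the $n$-dimensional form of Teleman's theorem. Every surface of Theorem \ref{known} satisfies the hypothesis of the corollary, and for these surfaces the two conclusions agree. Since this hypothesis is known only as a consequence of Theorem \ref{known}, we do not obtain a new proof of that theorem; nor do we use it.

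For $n\geq3$, curves were known on special classes, notably LCK manifolds with potential and Kato manifolds obtained by blowing up; see \cite{IOP} and \cite[\S47.2.3]{OV2}, where the general problem is raised. In those cases a pseudoconvex hypersurface is given from the start.

Two stronger statements are false. Regularity cannot be dropped from the existence of a curve, because the Inoue surfaces $S_M$ are LCK \cite{Tr}. Moreover, curves cannot be replaced by a shell: section \ref{example} gives a threefold with $b_1=1$ and a regular LCK form which has no non-separating strongly pseudoconvex hypersurface. We do not know whether assertion 1.\ holds for irregular forms, and we do not treat LCK metrics with non-cyclic monodromy.

\subsection{The tools}

Besides elliptic theory and Hironaka's theorems, we use the following results. Our convention is $dd^c=\frac i\pi\partial\dbar$, and $\Delta$ denotes a disc. A closed subset of a complex $n$-manifold is called {\it thin} if its $(2n-1)$-dimensional Hausdorff measure vanishes.

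\begin{itemize}
\item {\bf Siu} \cite{Siu}. The points where a closed positive current of bidimension $(n,n)$ has Lelong number $\geq1$ form an analytic set of dimension $\leq n$.
\item {\bf Shiffman} \cite{Sh}. A thin set $B$ disconnects no domain, and bounded holomorphic functions extend across it. Every point is the centre of arbitrarily small coordinate polydiscs $\Delta\times\Delta'$ with $B\cap(\partial\Delta\times\overline{\Delta'})=\emptyset$.
\item {\bf Wente} \cite{We}. For real $F,G\in W^{1,2}(\Delta)$, the equation $dd^c\varphi=dF\wedge dG$ has a solution in $W^{1,2}_0(\Delta)$ with $\|\varphi\|_\infty\leq C\|dF\|_2\|dG\|_2$.
\item {\bf Fujita} \cite[1.4.35 and \S1.8]{Laz}. A projective scheme carries a line bundle $A$ such that $A\otimes L$ is globally generated for every numerically trivial line bundle $L$.
\item {\bf Grauert} \cite{Gr}. If $D$ is a compact effective divisor in a complex manifold and $\OO(-D)|_D$ is ample, the connected components of $D$ can be contracted to normal points.
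\end{itemize}

\subsection{The strategy of the proof}

The K\"ahler manifold $Y$ has a large end, which is almost flat, and a small end of finite volume. Rounding the coefficients in (\ref{reg}) gives a line bundle which is positive on the large end and asymptotically trivial on the small one. Its sections embed the large end in a projective space (section \ref{sections}).

These sections map the small end with finite volume. This allows us to replace the small end by a compact set, and we obtain a manifold $\tY$ on which high powers of $\gamma^{-1}$ act bimeromorphically (section \ref{filling}). They send arbitrarily many independent cohomology classes into a fixed finite-dimensional space. The classes which are lost must be detected by rational curves in $\tY$.

The remaining difficulty is that a compact curve in $\tY$ might correspond to an open curve in $Y$, running into the small end. We exclude this by a finiteness argument for the jets of its translates (section \ref{curves}).

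Weighted $\dbar$-theory for asymptotically trivial bundles on the cyclic cover, based on Taubes' method \cite{Ta}, is also the framework of \cite{OAI}. There too, open curves are excluded by comparing their translates with a finite-dimensional space, although by a different argument. Infinite divisors on the cover were studied earlier in \cite{DT}. We use peak sections as in \cite{Ti}, and the filling is in the spirit of finite volume compactifications such as \cite{SY}.

\section{Background material}

\subsection{Regular forms}

The primitive class in $H^1(X,\Z)$ which defines $Y$ is dual to a connected hypersurface \cite{MP}. So there is a smooth proper function $t:Y\to\R$, with $t\circ\gamma=t+1$, whose integer levels $M_a:=\{t=a\}$ are regular and connected. Put $Y_a:=\{t\leq a\}$. The Hermitian form $g:=c^{-t}\omega$ is $\gamma$-invariant. Norms and derivatives refer to $g$ unless stated otherwise.

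The cellular chains of $Y$ form a finite complex of free modules over the principal ideal domain $\Lambda$, and its $\Lambda$-dual computes $H^*_c(Y,\R)$. The universal coefficient theorem has two consequences. First, the $\Lambda$-linear maps $H_2(Y,\R)\to\Lambda$ are exactly the maps
\begin{equation}\label{pair}
z\longmapsto\langle v,z\rangle:=\sum_k\Big(\int_zv_k\Big)T^k\ ,
\end{equation}
with $v$ a closed compactly supported 2-form. Second, the eigenvalues of $\gamma^*$ on $H^3_c(Y,\R)$ are those of $\gamma_*$ on $H_2(Y,\R)$. They come from the torsion submodule, which is finite-dimensional and defined over $\mathbb Q$.

\begin{lm}\label{crit}
If $c$ is not an eigenvalue of $\gamma_*$ on $H_2(Y,\R)$, then $\omega$ is regular.
\end{lm}
\pf A partition of unity gives $\omega=\sum c^kv_k$ with $v$ compactly supported. The closed form
$$v':=\sum_{k\geq1}c^{k-1}dv_k=-\sum_{k\leq0}c^{k-1}dv_k$$
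has compact support, and $(\gamma^*-c)v'=dv$. By hypothesis $v'=dv''$ with $v''$ compactly supported. Take $w:=v-(\gamma^*-c)v''$.
\qed

\subsection{The weighted Dolbeault complex}

For $\lambda\in\C^*$ let $A^q_\lambda$ be the space of $(0,q)$-forms $\alpha$ on $Y$ with $\gamma^*\alpha=\lambda\alpha$. The complex $(A^\bullet_\lambda,\dbar)$ computes the cohomology of a flat line bundle $L_\lambda$ on $X$. For the next lemma compare \cite{OVV2}, which treats manifolds with potential, and \cite{Gen}, where the analytic Fredholm theorem is used in the same way to prove a generic $dd^c$-lemma.

\begin{lm}\label{van}
For $\lambda$ outside a closed discrete subset of $\C^*$, all the groups $H^q(X,L_\lambda)$ vanish.
\end{lm}
\pf Let $g_0=e^{-f}\omega$ be a Gauduchon metric on $X$. If $|\lambda|=c^s$, then $L_\lambda$ has a metric with Chern form $s\,dd^cf$. The equation $dd^cg_0^{n-1}=0$ gives
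$$\deg L_\lambda=s(n-1)\int_Xdf\wedge d^cf\wedge g_0^{n-1}\ ,$$
which tends to $-\infty$ as $\lambda\to0$. The degrees of the invertible subsheaves of $\Omega^q_X$ are bounded above \cite{LT}. Hence the analytic set of all $\lambda$ with $H^0(\Omega_X^q\otimes L_\lambda)\neq0$ is discrete.

The K\"ahler Laplacian of $\omega$ defines operators $\Box:A^q_\lambda\to A^q_{\lambda/c}$. For $\lambda=e^z$ they are equivalent to the operators $c^te^{-zt}\Box e^{zt}$ on $X$, which form a holomorphic elliptic family of index 0.

Suppose $|\lambda|^2=c^{q+1-n}$. Then $\langle\Box\alpha,\alpha\rangle_\omega\,\omega^n$ is $\gamma$-invariant, so we may integrate by parts on $X$. As $2\Box=dd^*+d^*d$, the equation $\Box\alpha=0$ implies $d\alpha=0$, so $\bar\alpha$ is holomorphic. Therefore $\Box$ is invertible at a general point of this circle. By the analytic Fredholm theorem it is invertible, in all degrees, for $\lambda$ outside a discrete set. For such $\lambda$ it is a null-homotopic isomorphism of complexes, which proves the lemma.
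\qed

From now on $\omega$ is regular. Fix $\tau\in(1,c)$, close to $c$, such that the circle $|\lambda|=\tau$ misses the set of Lemma \ref{van}. Let $L^2_\tau$ be the space of forms $\alpha$ with $\tau^{-t}\alpha\in L^2(Y,g)$.

\begin{lm}\label{weighted}
Compactly supported $(0,q)$-forms satisfy $\|\alpha\|\leq C(\|\dbar\alpha\|+\|\dbar^*\alpha\|)$, with norms and adjoint taken in $L^2_\tau$. A $\dbar$-closed $(0,q)$-form which belongs to $L^2_\tau$ with all its derivatives has a $\dbar$-primitive which is $O(\tau^t)$ with all its derivatives.
\end{lm}
\pf The transform $\alpha\mapsto\sum_k\lambda^{-k}(\gamma^k)^*\alpha$ identifies the weighted complex isometrically with the direct integral of the Dolbeault complexes of $L_\lambda$ over $|\lambda|=\tau$. Their Laplacians are invertible, uniformly on this compact circle. So the weighted Laplacian is invertible. The bounds on derivatives follow from local elliptic and Sobolev estimates, which are uniform by periodicity.
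\qed

We also need the closed real 2-form
$$\sigma:=\sum_k\tau^kw_k\ ,$$
which need not be of type $(1,1)$. Since $|t-k|$ is bounded on the support of $w_k$, we have $|\tau^{-t}\sigma-g|\leq C(c-\tau)$. We take $\tau$ so close to $c$ that
\begin{equation}\label{tame}
\tfrac12\,\tau^{lt}P\wedge g^l\leq P\wedge\sigma^l\leq2\,\tau^{lt}P\wedge g^l
\end{equation}
for every $l$ and every strongly positive $(n-l,n-l)$-form $P$.

\section{A linear system on the cyclic cover}\label{sections}

\subsection{The line bundle}

\begin{pr}\label{bundle}
There is a Hermitian holomorphic line bundle $\LL$ on $Y$, with Chern form $\theta$, such that:
\begin{enumerate}
\item On $\{t<0\}$ it has a unitary frame in which the Chern connection is $d-2\pi i\eta$, where the real 1-form $\eta$ is $O(\tau^t)$ with all its derivatives.
\item On $\{t\geq0\}$ the form $\theta-\omega$ is $O(\tau^t)$ with all its derivatives.
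\end{enumerate}
\end{pr}
\pf Write $w=\sum_ix_iw^i+d\beta$. Here $x_i\in\R$, the form $\beta$ has compact support, and the $w^i$ are Chern forms of line bundles with unitary connections, trivial outside a compact set. For large $k_0$,
$$\theta_0:=\sum_{k\geq k_0}\Big(\sum_i\lfloor c^kx_i\rfloor w^i_k+c^kd\beta_k\Big)$$
is the Chern form of a line bundle with a unitary connection $\nabla$ which is trivial on $\{t<0\}$.

The difference $\theta_0-\omega$ is bounded with all its derivatives. Thus the $\dbar$-closed form $\theta_0^{0,2}$, which vanishes on $\{t<0\}$, satisfies the hypothesis of Lemma \ref{weighted}. We get a real 1-form $\eta=O(\tau^t)$ on $Y$ with $\dbar\eta^{0,1}=-\theta_0^{0,2}$. The connection $\nabla-2\pi i\eta$ has curvature of type $(1,1)$ and defines $\LL$.
\qed

\subsection{Embedding the large end}

\begin{pr}\label{system}
There are an integer $R>1$ and holomorphic sections $s=(s_0,\dots,s_{2n+1})$ of $\LL$ such that:
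\begin{enumerate}
\item $|s|\to0$ as $t\to-\infty$.
\item The map $\Psi:=[s]$ to $\P:=\P^{2n+1}$ is defined, injective and immersive on $\{t\geq R-1\}$.
\item The $s_i$ satisfy no homogeneous polynomial relation.
\end{enumerate}
\end{pr}
\pf Give $Y$ a complete Hermitian metric equal to $g$ for $t\leq0$ and to $\omega$ for $t\geq1$. Use a weight equal to $\tau^{-2t}$ for $t\leq0$ and to 1 for $t\geq1$. Let $\HH$ be the Hilbert space of square integrable holomorphic sections of $\LL$. By local elliptic estimates its elements are $O(\tau^t)$ as $t\to-\infty$, which gives 1.

Consider the estimate $\|\alpha\|\leq C(\|\dbar\alpha\|+\|\dbar^*\alpha\|)$ for $\LL$-valued $(0,1)$-forms with compact support. For supports in $\{t\ll0\}$ it follows from Lemma \ref{weighted}, because $\eta\to0$. For supports in $\{t\gg0\}$ it follows from the Bochner--Kodaira inequality. Indeed, the Ricci form of $\omega$ is $\gamma$-invariant and $\tau<c$, so the Chern form of $\LL\otimes K_Y^{-1}$ is at least $\omega/2$ there. An estimate outside a compact set implies that $\dbar$ has closed range on sections \cite[\S3.1]{MM}. Hence
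\begin{equation}\label{dist}
{\rm dist}(f,\HH)\leq C\|\dbar f\|\ .
\end{equation}

As $t(y)\to+\infty$, the data $(Y,\omega,\LL)$ based at $y$ converge smoothly on balls of any fixed radius to flat $\C^n$ with its Gaussian line bundle. Take a polynomial section of this model and cut it off on a large ball. Transplanted to $y$, it has arbitrarily small $\dbar$. By (\ref{dist}) it is close in $L^2$ to an element of $\HH$, hence close in $C^1$ on smaller balls. By the mean value inequality this element is uniformly small at the points of $\{t\geq2\}$ far from $y$.

These peak sections show that $\dim\HH=\infty$. They also show that, for large $R$, $\HH$ has no base point on $\{t\geq R-1\}$ and separates points and tangent vectors there. For points at bounded distance one uses affine polynomials, and for distant points one uses constants.

The usual dimension count now applies on each compact set of points, of pairs of distinct points, or of tangent directions in this region. By Baire's theorem, 2.\ holds for a residual set of $s\in\HH^{2n+2}$.

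For 3., fix a degree $m$. Since $\dim\HH=\infty$, there are sections whose multiplicities at a given point satisfy $\mu_0\geq1$ and $\mu_{i+1}>m\mu_i$. Their monomials of degree $m$ have distinct multiplicities, so they are linearly independent. This is expressed by the non-vanishing of a polynomial function on $\HH^{2n+2}$, so it holds on a dense open set. Apply Baire's theorem again.
\qed

Put $Y^*:=\{s\neq0\}$, and let $U\subset Y^*$ be the set where $\Psi$ is an immersion. The complement $Y\setminus U$ is the common zero set of the Wronskians of $s$. It is analytic and lies in $\{t<R-1\}$.

\section{Filling in the small end}\label{filling}

\subsection{A volume estimate}

\begin{lm}\label{mass}
Let $a\geq R-1$ be an integer, and let $Y'$ be an open subset of $Y_a$ containing $U\cap Y_a$. Let $u:Y'\to\R$ be smooth, with all sets $\{u\geq-\ell\}$ compact. Suppose that $\kappa:=m\theta+dd^cu\geq0$ for some $m>0$. Then
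$$\int_{Y'}\kappa^j\wedge\sigma^{n-j}<\infty\qquad(0\leq j\leq n)\ .$$
Moreover, there are smooth functions $0\leq\chi_\nu\leq1$ with compact support in $U\cap Y_a$, eventually equal to 1 on each compact subset of $U\cap Y_a$, such that
$$\int d\chi_\nu\wedge d^c\chi_\nu\wedge\kappa^j\wedge\sigma^{n-1-j}\longrightarrow0\qquad(0\leq j<n)\ .$$
\end{lm}
\pf All these integrands are non-negative by (\ref{tame}). The first assertion holds for $j=0$ because $\tau>1$. Assume it for some $j<n$, and put $P:=\kappa^j\wedge\sigma^{n-1-j}$. Since $\theta=O(\tau^t)$ on $Y_a$, we have $|\theta\wedge P|\leq C\sigma\wedge P$.

Let $\rho_\ell$ increase from 0 on $(-\infty,-2\ell]$ to 1 on $[-\ell,\infty)$, with $\rho_\ell'\leq2/\ell$. For large $\ell$, Stokes' theorem gives
$$\int\rho_\ell(u)\,\kappa\wedge P+\int\rho'_\ell(u)\,du\wedge d^cu\wedge P=\int_{M_a}d^cu\wedge P+m\int\rho_\ell(u)\,\theta\wedge P\leq C\ .$$
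This proves the assertion for $j+1$. It also shows that the energy of $\rho_\ell(u)$ with respect to $P$ is $O(1/\ell)$. Finally, multiply $\rho_\ell(u)$ by a logarithmic cut-off of the analytic set $Y\setminus U$. Its energy can be made arbitrarily small, because $P$ is smooth on the compact support of $\rho_\ell(u)$.
\qed

\subsection{The filling}

\begin{pr}\label{fill}
There is a complex manifold $\tY$ containing $U$ as an open subset, with the following properties:
\begin{enumerate}
\item $\tY$ is the disjoint union of $\{t\geq R\}$ and a relatively compact domain $\Omega$ with boundary $M_R$. The set $B:=\tY\setminus U$ is compact and has measure zero.
\item $\Psi|_U$ extends to a holomorphic map $p:\tY\to\P$.
\item There is an effective divisor $E$ with support in $B$ such that, near any given compact set, $p^*\OO(m)\otimes\OO(-E)$ is positive for large $m$. In particular, all compact complex subspaces of $\tY$ are projective.
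\end{enumerate}
\end{pr}
\pf Apply Lemma \ref{mass} to $u=\log|s|$ on $Y^*\cap Y_a$, with $m=1$. Then $\kappa$ is the pull-back of the Fubini--Study form. Let $\varphi$ be a $(2n-1)$-form on $U\cap Y_a$, vanishing near $M_a$, such that $\varphi$ and $d\varphi$ are bounded with respect to $\kappa$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{stokes}
\int_{U\cap Y_a}d\varphi=-\lim_\nu\int d\chi_\nu\wedge\varphi=0\ .
\end{equation}
So $\Psi_*[U\cap Y_a]$ is a closed positive current on $\P\setminus\Psi(M_a)$. Its Lelong number is at least 1 at every image point. By Siu's theorem, $\Psi(Y^*\cap Y_a)$ lies in an analytic set of pure dimension $n$, away from $\Psi(M_a)$. The sets $\Psi(M_{R+1})$ and $\Psi(M_{R+2})$ are disjoint. Hence $\Psi(Y^*\cap Y_R)$ lies in such an analytic set near {\it every} point of $\P$.

Consider the space of all irreducible germs of $n$-dimensional analytic subsets of $\P$. It is a Hausdorff normal complex space, whose charts are the normalizations of locally closed analytic sets. Its projection $p$ to $\P$ has discrete fibres. By the universal property of normalization, $\Psi$ lifts to a holomorphic map $\tilde\Psi:Y^*\to V$, where $V$ is a connected component of this space. The map $\tilde\Psi$ is a local isomorphism on $U$. By the previous paragraph, $\tilde\Psi(Y^*\cap Y_R)$ is relatively compact in $V$.

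Let $d_a(v)$ be the number of preimages of $v\in V$ in $U\cap Y_a$. Apply (\ref{stokes}) to test forms on the Zariski open set where $V$ is smooth and $p$ is immersive. It follows that $d_a$ is almost everywhere constant on each component of $V\setminus\tilde\Psi(M_a)$. In particular $d_{R-1}$ is constant near the connected hypersurface $\tilde\Psi(M_R)$, so $d_R$ jumps by one across it. Therefore $V\setminus\tilde\Psi(M_R)$ has two components $V_-$ and $V_+$, on which $d_R$ equals $d+1$ and $d$.

If $d>0$, a relatively compact set is dense in $V$, so $V$ is compact. Then $p(V)$ is a proper algebraic subset of $\P$, contrary to Proposition \ref{system}. Hence $d=0$. Thus $V_-$ is relatively compact, and $\tilde\Psi$ identifies $U\cap\{t<R\}$ with an open subset of full measure in $V_-$.

Glue $\{t\geq R\}$ to $V_-$ along $M_R$. The singular set of the resulting space is compact and disjoint from $U$. Let $\tY$ be a resolution obtained by blowing up an ideal whose zero set is the singular set, and let $E$ be the exceptional divisor. Assertion 3.\ holds because $\OO(-E)$ is relatively ample and $V\to\P$ has discrete fibres.
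\qed

\begin{lm}\label{thin}
The set $B$ is thin. A bounded smooth function on $U\cap\Omega$ with square integrable differential belongs to $W^{1,2}(\Omega)$. The form $\sigma|_U$ is locally integrable on $\tY$, and is closed as a current.
\end{lm}
\pf Let $e$ be the canonical section of $\OO(E)$. For suitable $m$ and a suitable metric on $\OO(E)$, the form
$$\kappa=m\theta+dd^cu\ ,\qquad u:=m\log|s|+\log|e|\ ,$$
is the restriction to $U$ of a K\"ahler form near $\overline\Omega$. The function $u$ satisfies the hypothesis of Lemma \ref{mass} on $(Y^*\cap Y_R)\setminus\tilde\Psi^{-1}({\rm Sing}\,V)$.

Extend the resulting functions $\chi_\nu$ by zero. They vanish near $B$ and tend to 1 in $W^{1,2}(\Omega)$. So $B$ has capacity zero, hence is thin \cite[\S4.7]{EG}. The second assertion follows on multiplying the function by $\chi_\nu$.

At a point of $U$, take a $\kappa$-unitary frame in which $\sigma^{1,1}$ is diagonal, with eigenvalues $\lambda_i>0$. Since $\tau^{-t}\sigma$ is close to $g$, the coefficients of $\sigma^{2,0}$ are $O(\sqrt{\lambda_i\lambda_j})$, with $i\neq j$. It follows that
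$$|\sigma|_\kappa\leq C\,\frac{\sigma\wedge\kappa^{n-1}}{\kappa^n}\ ,\qquad
|d\chi\wedge\sigma|^2_\kappa\leq C\,\frac{d\chi\wedge d^c\chi\wedge\sigma\wedge\kappa^{n-2}}{\kappa^n}\cdot\frac{\sigma\wedge\kappa^{n-1}}{\kappa^n}\ .$$
By Lemma \ref{mass}, $\chi_\nu\sigma\to\sigma$ and $d(\chi_\nu\sigma)\to0$ in $L^1(\Omega)$.
\qed

\subsection{Extending the bundles and the deck transformations}

Put $\LL_j:=(\gamma^{-j})^*\LL$ and $s^j:=(\gamma^{-j})^*s$.

\begin{pr}\label{ext}
Let $O\subset\tY$ be an open set such that $t<j$ on $O\cap U$. Then $\LL_j|_{O\cap U}$ extends to a holomorphic line bundle on $O$ with vanishing Chern class. The norms of its local frames, defined on $U$, are bounded above and away from zero near every point. The sections $s^j$ extend holomorphically.
\end{pr}
\pf In the unitary frame of Proposition \ref{bundle}, the Dolbeault operator of $\LL_j$ is $\dbar-2\pi i\eta_j^{0,1}$. Embed $X$ smoothly in a Euclidean space, with coordinates $x_i$, and write $\eta_j=\sum f_idx_i$, where $f_i$ and $df_i$ are $O(\tau^t)$. With $\rho:=\tau^{t/2}$ we have
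$$f\,dx=(f/\rho)\,d(\rho x)-(fx/\rho)\,d\rho\ .$$
So $\eta_j$ is a finite sum $\sum F_idG_i$, where the functions $F_i$, $G_i$ and their differentials are $O(\tau^{t/2})$. In particular
\begin{equation}\label{energy}
dF_i\wedge d^cF_i+dG_i\wedge d^cG_i\leq C\sigma^{1,1}\ .
\end{equation}
By Lemma \ref{thin} these functions belong to $W^{1,2}_{\rm loc}(O)$. Thus $\eta_j\in L^2_{\rm loc}$, and the current $d\eta_j=\sum dF_i\wedge dG_i$ is an integrable form of type $(1,1)$. Hence $\eta_j^{0,1}$ is $\dbar$-closed on $O$.

Near any point of $O$ we can therefore solve $\dbar h=-2\pi i\eta_j^{0,1}$ with $h\in W^{1,2}$. The function $h$ is smooth on $U$, where $e^{-h}$ is a holomorphic frame of $\LL_j$. Two solutions differ by a holomorphic function. So these frames define a line bundle on $O$ which comes from $H^1(O,\OO)$, and its Chern class vanishes.

It remains to bound ${\rm Re}\,h$. Take a polydisc $\Delta\times\Delta'$ as in Shiffman's theorem, and put $\Delta_b:=\Delta\times\{b\}$. Choose a cut-off function $\chi$ on $\Delta$ such that the support of $1-\chi$ in the closed polydisc misses $B$. Since $\sigma$ is closed, the distribution $b\mapsto\int_{\Delta_b}\chi\sigma$ has as its differential the fibre integral of the smooth form $d\chi\wedge\sigma$. Hence, after shrinking $\Delta'$, the areas $\int_{\Delta_b}\sigma$ are essentially bounded.

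For almost every $b$, the functions $h$, $F_i$, $G_i$ restrict to $W^{1,2}(\Delta_b)$, and there
$$dd^c\,{\rm Re}\,h=\sum dF_i\wedge dG_i\ .$$
The boundary values of $h$ are bounded uniformly in $b$. By (\ref{energy}), so are the Dirichlet integrals of $F_i$ and $G_i$. Wente's inequality bounds $|{\rm Re}\,h|$ almost everywhere, hence everywhere on $U$ in the polydisc. In the frame $e^{-h}$ the sections $s^j$ are now bounded holomorphic functions, so they extend across $B$.
\qed

For $j\geq R$ we may take $O=\Omega\cup\{R\leq t<j\}$. Thus $\LL_j$ and $s^j$ extend to all of $\tY$; we keep the same notation. On any given compact subspace, $\LL_j$ is numerically trivial for large $j$. Define, with closures taken in $\tY$,
$$K:=\bigcap_{k>0}\overline{U\cap\{t<-k\}}\ .$$
This set is compact, non-empty and connected. Since $|s|\to0$ at the small end, the bound on the frames shows that
\begin{equation}\label{vanK}
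s^j|_K=0\qquad(j\geq R)\ .
\end{equation}
Let $S\subset\tY$ be the zero set of $s^R$. It contains $K$ and misses $\{t\geq2R\}$. So it is compact, and therefore projective.

\begin{pr}\label{mero}
The identity of $U$ defines a meromorphic map $Y\dashrightarrow\tY$. For $j\geq R$, the map $\gamma^{-j}$ defines a bimeromorphic self-map of $\tY$, which is an isomorphism outside compact sets.
\end{pr}
\pf In both cases we have a manifold $Q$, an open set $U'\subset Q$ with thin complement, and an open embedding $\phi:U'\to U$. The composite $p\circ\phi$ is given by sections $s'$ of a line bundle on $Q$. The data $(Q,U',s')$ are $(Y,U,s)$ and $(\tY,U\cap\gamma^jU,s^j)$ respectively.

The graph of $\phi$ is connected. As $p$ is immersive on $U$, it is open in the analytic set
$$\{(x,x')\in Q\times\tY\ |\ s'(x)\hbox{ lies on the line }p(x')\}\ .$$
Let $\Gamma$ be the irreducible component which contains it. Remove from $\Gamma$ the analytic subset where $\Gamma\to Q$ is not a local isomorphism, and then the thin preimage of $Q\setminus U'$. What remains is connected and dense, and the graph is open and closed in it. So $\Gamma$ is the closure of the graph.

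The closures of the sets $U\cap Y_a$ form a compact exhaustion of $\tY$, and $\phi$ changes $t$ by a constant. Hence $\Gamma$ is proper over $Q$, and in the second case over both factors. The last assertion holds because $\{t\geq R\}\subset U$.
\qed

\section{Curves}\label{curves}

\subsection{No compact curve runs into the small end}

\begin{thry}\label{lift}
Let $\Sigma$ be a compact connected Riemann surface, and let $\nu:\Sigma\to\tY$ be a non-constant holomorphic map whose image meets $\{t>R\}$. Then there is a holomorphic map $\alpha:\Sigma\to Y$ which agrees with $\nu$ outside a finite set.
\end{thry}
\pf Pull back the graph of $Y\dashrightarrow\tY$ to $Y\times\Sigma$. Take the irreducible component which contains the graph of $\nu$ near a point mapped into $\{t>R\}$, and let $\Sigma^*$ be its normalization. The projection $\alpha:\Sigma^*\to Y$ is proper, and it agrees with $\nu$ outside the discrete set $\alpha^{-1}(Y\setminus U)$. So $\Sigma^*\to\Sigma$ is generically injective, hence an open embedding. Moreover $t\circ\alpha$ is bounded above.

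We must prove that $\Sigma^*=\Sigma$. Suppose that $\Sigma^*$ has a boundary point $\zeta_0$. By properness, $t\circ\alpha\to-\infty$ at $\zeta_0$. For $k\geq R$, Proposition \ref{mero} gives holomorphic maps $\nu_k:=\gamma^k\circ\nu:\Sigma\to\tY$. Each $\nu_k$ agrees with $\gamma^k\circ\alpha$ outside a discrete subset of $\Sigma^*$. Hence $\nu(\zeta_0)$ and all the points $\nu_k(\zeta_0)$ belong to $K$.

For large $j$ the bundle $\nu^*\LL_j$ has degree zero, while its sections $\nu^*s^j$ vanish at $\zeta_0$ by (\ref{vanK}). So $s\circ\gamma^{-j}\circ\alpha\equiv0$. On the other hand $s\circ\alpha\not\equiv0$. Let $l\geq0$ be the largest integer with $s\circ\gamma^{-l}\circ\alpha\not\equiv0$. Choose a component $f$ of $s$ with $f\circ\gamma^{-l}\circ\alpha\not\equiv0$, and let $f_j$ be the corresponding component of $s^j$. For $j\geq R+l$ we have
\begin{equation}\label{tri}
\nu_k^*f_j\equiv0\quad(R\leq k<j-l)\ ,\qquad\nu_{j-l}^*f_j\not\equiv0\ .
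\end{equation}
Let $\mu$ be the order of $\nu_{j-l}^*f_j$ at $\zeta_0$. By the bound on frames in Proposition \ref{ext}, the function $|f\circ\gamma^{-l}\circ\alpha(\zeta)|$ is comparable to $|\zeta-\zeta_0|^\mu$ as $\zeta\to\zeta_0$ in $\Sigma^*$. Therefore {\it $\mu$ does not depend on $j$}.

Let $S_\mu$ be the projective scheme defined by the ideal $\mathcal I_S^{\mu+1}$. Since $\nu_k(\zeta_0)\in S$, the $\mu$-jet of $\nu_k$ at $\zeta_0$ is a morphism
$$J_k:{\rm Spec}\,\C[\zeta]/(\zeta^{\mu+1})\longrightarrow S_\mu\ .$$
Let $A$ be the line bundle on $S_\mu$ given by Fujita's theorem. For large $j$, the bundle $A\otimes\LL_j^{-1}$ has a section which does not vanish at $\nu_{j-l}(\zeta_0)$. Its product with $f_j$ is a section of $A$. By (\ref{tri}) this product vanishes on $J_k$ for $R\leq k<j-l$, but not on $J_{j-l}$. These infinitely many sections are linearly independent, which contradicts $\dim H^0(S_\mu,A)<\infty$.
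\qed

\subsection{Rational curves and compactly supported classes}

\begin{pr}\label{detect}
Let $v$ be a closed compactly supported 2-form on $Y$ whose integral over every rational curve vanishes. Then $\langle v,z\rangle=0$ for every $z\in H_2(Y,\R)$.
\end{pr}
\pf Suppose $\langle v,z\rangle\neq0$. Put $d:=\dim H^2_c(\Omega,\R)$, which is finite. For $v'=\sum_{i=0}^db_iv_i$, with the $b_i$ not all zero,
$$\langle v',z\rangle=\Big(\sum b_iT^{-i}\Big)\langle v,z\rangle\neq0\ .$$
So there are finitely many translates of a cycle representing $z$ such that each $v'$ has a non-zero period on one of them. After applying a high power of $\gamma$, we may assume that these cycles and the supports of $v_0,\dots,v_d$ lie in $\{R<t<j\}$ for some integer $j$. Every $v'$ is then a closed form on $\tY$, and its class in $H^2(\tY,\R)$ is not zero.

A rational curve in $\tY$ either misses $\{t>R\}$, or comes from a rational curve in $Y$ by Theorem \ref{lift}. In both cases $v'$ has integral zero on it.

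By Hironaka's theorem there is a finite composition $q:\Gamma\to\tY$ of blow-ups with compact smooth centres such that $r:=\gamma^j\circ q:\Gamma\to\tY$ is holomorphic. The closed current $q_*r^*v'$ is supported in the closure of $U\cap Y_0$, a compact subset of $\Omega$. By the choice of $d$, we can choose $v'$ so that this current is exact.

The class $[r^*v']$ vanishes on all rational curves of $\Gamma$. Such a class is a pull-back under $q$. Indeed, for one blow-up, the lines in the fibres show that the coefficients of the exceptional divisors are zero. The class downstairs again vanishes on rational curves, since these lift to the blow-up, and we continue by induction. Therefore
$$[r^*v']=q^*q_*[r^*v']=0\ .$$
It follows that $[v']=r_*[r^*v']=0$, a contradiction.
\qed

\subsection{Covers without compact curves}

\begin{pr}\label{point}
If $Y$ contains no compact curve, its small end can be filled in with one point $o$, so that $Y\cup\{o\}$ is a normal complex space.
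\end{pr}
\pf We first show that $Y\setminus U$ is discrete. For $j\geq R$, the Wronskians of $s^j$ define a compact, hence projective, analytic subset of $\tY$. On $\{t>R\}$ it coincides with $\gamma^j(Y\setminus U)$. If $Y\setminus U$ had positive dimension, then for large $j$ this set would contain a compact curve meeting $\{t>R\}$. Theorem \ref{lift} would give a compact curve in $Y$.

We can therefore choose a real number $a<0$ with $\{t=a\}\subset U$. Since $B$ is thin, this level bounds a relatively compact open set $O\subset\tY$ with $O\cap U=U\cap\{t<a\}$. By Proposition \ref{ext}, $\LL$ and $s$ extend to $O$, with $c_1(\LL)=0$.

The map $[s]=p$ is holomorphic, so $s$ generates the ideal of a divisor $D$ in $O$, and $\LL\simeq p^*\OO(1)\otimes\OO(D)$. The support of $D$ contains $K$ and lies in the compact set $B\cap O$. Put $D':=mD+E|_O$. For large $m$, the bundle $\OO(-D')$ has the Chern class of the positive bundle $p^*\OO(m)\otimes\OO(-E)$, so it is ample on $D'$. By Grauert's theorem there is a contraction $O\to W$ of $D'$ to finitely many normal points. Let $o$ be the image of the connected set $K$.

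The injective map $O\cap U\to W$ tends to $o$ as $t\to-\infty$. For a large integer $k$ it therefore extends across the discrete set $Y\setminus U$ to a holomorphic map $\phi:\{t<-k\}\to W$. This map has discrete fibres, so it is open. Being generically injective, it is injective, and it is an open embedding because $W$ is normal. It omits $o$, since $o$ is its limit at the small end.

Take a connected punctured neighbourhood of $o$ which misses $\phi(M_{k'})$, where $k'=-k-1$. The set $\phi(\{t<k'\})$ meets it in a non-empty open and closed subset, hence contains it. So the small end is a punctured neighbourhood of $o$.
\qed

\noindent{\bf Proof of Theorem \ref{main}:} 1. Suppose that the classes of rational curves generate a submodule of $H_2(Y,\R)$ of rank less than $\beta_2$. Then a non-zero $\Lambda$-linear map $H_2(Y,\R)\to\Lambda$ vanishes on them. By (\ref{pair}), this contradicts Proposition \ref{detect}. So $Y$ contains $\beta_2$ rational curves with $\Lambda$-independent classes. Their images in $X$ are distinct.

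2. Suppose $\beta_2=0$. By (\ref{pair}) all periods of the forms $w_k$ vanish, and by (\ref{reg}) so do those of $\omega$. Hence $Y$ has no compact curve, and Proposition \ref{point} applies. The map $\gamma^{-1}$ extends to an automorphism of $Y\cup\{o\}$ which contracts this space to $o$.

We finish with the argument of \cite{OV1}. For large $k$, consider the Banach space of bounded holomorphic functions on $\{t<-k\}\cup\{o\}$ which vanish at $o$. The operator $(\gamma^{-1})^*$ on it is compact, with spectral radius less than 1. The space maps equivariantly onto $\mathfrak m_o/\mathfrak m_o^2$, where the operator is invertible. By the Riesz decomposition, a finite-dimensional invariant subspace, on which the operator is invertible, already maps onto $\mathfrak m_o/\mathfrak m_o^2$.

A basis of this subspace gives a local embedding $\Phi$ at $o$ into some $\C^q$, with $\Phi\circ\gamma^{-1}=A\circ\Phi$ for an invertible linear contraction $A$. By equivariance $\Phi$ extends to an embedding of $Y\cup\{o\}$. So $X$ embeds in the Hopf manifold $(\C^q\setminus\{0\})/\langle A\rangle$.

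Choose a Hermitian norm with $\|A\|<1$. A small sphere cuts $\Phi(Y)$ in the link of $o$, which is a connected strongly pseudoconvex hypersurface. It separates the ends of $Y$ and is disjoint from its translates. Hence it embeds in $X$ as a non-separating hypersurface.

The cover $Y$ is an increasing union of copies of a punctured cone over this link. So $H_*(Y,\R)$ is finite-dimensional. The Euler characteristic of $X$ is the alternating sum of the $\Lambda$-ranks of these groups, and it vanishes.

Finally, intersect $\Phi(Y\cup\{o\})$ with the members of a complete $A$-invariant flag. The dimension at the origin goes from $n$ to 0 and drops by at most one at each step. One of the intersections is therefore an $A$-invariant curve, and its quotient is a compact curve in $X$.
\qed

\section{A threefold without a global shell}\label{example}

\begin{pr}
There is a compact threefold with fundamental group $\Z$ and a regular LCK form which contains no compact connected non-separating strongly pseudoconvex hypersurface.
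\end{pr}
\pf Blow up the origin in the ball of $\C\times\C^2$, and use the chart $(x,y)\mapsto(x,xy)$. Embed the ball in this chart by $(z,z')\mapsto\varepsilon(z,Az')$, where $\varepsilon$ is small and $A\in U(2)$ is not scalar. These data define a Kato threefold $X_0$, which is LCK \cite{IOP}.

The cyclic cover of $X_0$ contains a chain of surfaces $D_k$, $k\in\Z$. Each is a plane blown up at $y=0$, hence is ruled over $\P^1$, and it meets its two neighbours along disjoint sections. Fix a direction which is not $A$-invariant, and let $C_k\subset D_k$ be the corresponding fibre. The curves $C_k$ are pairwise disjoint, and $C_k$ meets each of $D_{k\pm1}$ transversally in one point. They project to a smooth rational curve $C\subset X_0$.

Let $X$ be the blow-up of $X_0$ along $C$. It is LCK because $C$ is simply connected \cite{OVV1}. Here $H_2(Y,\R)\simeq\Lambda^2$, so its LCK forms are regular. Let $E_k\subset Y$ be the exceptional divisor over $C_k$, and let $D'_k$ be the strict transform of $D_k$. Then $D_k'$ contains a fibre of each of $E_{k\pm1}$, and $E_k$ contains a fibre of $D'_k$.

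A hypersurface as in the statement would lift to a compact hypersurface separating the ends of $Y$. Let $Y_-$ be its open pseudoconvex side. By the maximum principle, a compact curve in $\overline{Y_-}$ lies in $Y_-$. So if one fibre of $D'_k$ or of $E_k$ lies in $Y_-$, then all the fibres of that surface do. As $Y_-$ contains an end, it contains some $D'_k$. It then contains $E_{k\pm1}$ and $D'_{k\pm1}$, and by induction the whole chain. This is impossible, since the chain reaches both ends.
\qed

\end{document}
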